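\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bU}{\mathbf{U}}
\DeclareMathOperator{\Div}{Div}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{rem}{Remark}[section]

\title{\bf Long-range order for a rotation-invariant stochastic model of flocks in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a field of unit vectors in the plane which is transported by itself, aligns with its local averages and is perturbed by a noise. This is a constant-density, defect-free version of the Toner--Tu equations of flocking. The model is invariant under rotations and its interaction kernel has a finite second moment. Without transport, orientational order is therefore lost at every noise level, in agreement with the Mermin--Wagner theorem. We prove that with transport and a small noise, order persists in the whole plane for all times. We also construct a circle of mutually singular stationary states with true long-range order, so that the rotational symmetry is spontaneously broken. The kernel is required to have a tail which is not much lighter than $|z|^{-4}$. The proof is an induction on scales which combines a coupling argument, a concentration inequality and a velocity averaging lemma.
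\end{abstract}

\section{Introduction}

Large groups of animals or cells can travel in a common direction, although each individual reacts only to its neighbours and makes errors. Limit theorems now connect several of the models proposed for this behaviour. Much less is known about the behaviour itself, namely whether a common direction survives in an infinite system, for all times, at a fixed level of noise. This article answers that question for a planar model with full rotational symmetry.

\subsection{Models for collective dynamics: particles and fluctuating hydrodynamics}

In the Vicsek model \cite{vicsek}, agents move at constant speed and repeatedly adopt a noisy version of the mean direction of their neighbours. Diez \cite{diez} considers a piecewise deterministic version, in which the neighbours are weighted by an observation kernel $K$, and proves its convergence to a BGK equation. On larger scales, kinetic equations of this kind lead to fluid equations for a density and a mean direction $\Omega$, in which $\Omega$ is transported by a multiple of itself \cite{DM,DiM}.

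These limits hold on bounded time intervals and they remove the fluctuations. They do not decide the question raised by the simulations of \cite{vicsek}. At equilibrium, fluctuations forbid the breaking of a continuous symmetry in dimension two as soon as the interaction has a finite second moment \cite{MW,pfister}. Letting the particles move does not help if detailed balance is preserved \cite{tasaki}. Toner and Tu \cite{TT} argued that the transport of $\Omega$ by itself changes this conclusion.

The simplest setting for their prediction is a flock whose density is kept constant, called Malthusian in \cite{toner}, and which contains no vortex. Then $\Omega=e(\theta):=(\cos\theta,\sin\theta)$ for a continuous real function $\theta$. We study the equation
\begin{equation}\label{model}
\partial_t\theta+\lambda\, e(\theta)\cdot\nabla\theta=\nu\Delta\theta+\int_{\R^2}K(z)\big(\theta(x+z)-\theta(x)\big)\dd z+\sigma\xi,\qquad x\in\R^2,
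\end{equation}
where $\xi$ is a Gaussian noise, white in time and with finite range in space. For $K=0$ this is the rotation-invariant equation studied by renormalisation methods in \cite{CS,JE,SP}, with an isotropic diffusion. The integral is the small-angle form of alignment through an observation kernel. We take \eqref{model} as our model and do not derive it from a particle system.

\subsection{Difficulties, methods and contributions}

For $\lambda=0$, the variance of $\theta$ grows like $\sigma^2\log t$ and $\E\Omega$ tends to zero. For $\lambda>0$ and small noise, the physics literature predicts true long-range order, with exponents which are still debated \cite{toner,CS,chen,JE}. The nonlinearity is expected to dominate at large scales, so that the problem is not perturbative, and no invariant measure is known explicitly.

The closest rigorous results that we know are of two kinds. The first is the stability of equilibria of deterministic equations: see \cite{ACIT} and its references for Toner--Tu equations, and \cite{MSW,BF} for kinetic Vicsek equations. The second concerns stochastic conservation laws whose noise is itself conservative \cite{DGR,CKM}. Their linear part already has stationary solutions, so the Mermin--Wagner obstruction is absent. We know of no earlier proof that self-transport breaks the rotational symmetry in the plane.

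We prove this for \eqref{model} with small noise, under a lower bound on the tail of $K$ which is compatible with a finite second moment (Theorems \ref{thm1} and \ref{thm2}). The starting point is that \eqref{model} is a scalar conservation law. Three estimates are then available.
\begin{enumerate}[$\bullet$]
\item Two solutions driven by the same noise for a time $\tau$ become ordered on discs of radius slightly smaller than $\sqrt\tau$. This is a quantitative form of the coupling method for attractive particle systems \cite{rez}. It rests on Kruzhkov's entropies \cite{kruzhkov} and their nonlocal dissipation \cite{alibaud}.
\item The noise received during a time $\tau$ hardly affects averages over discs of radius slightly larger than $\sqrt\tau$. The argument is in the spirit of Kesten's variance bound \cite{kesten}.
\item Different values of $\theta$ travel in different directions, which damps oscillations. This is velocity averaging \cite{GLPS,DLM}, used as in \cite{LPT}.
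\end{enumerate}

The first two estimates also hold for $\lambda=0$. They leave a window of scales around $\sqrt\tau$ uncontrolled, and the third estimate has to close it. The difficulty is that velocity averaging needs a reference solution which is already flat, and returns a worse precision than it receives. A direct induction therefore fails.

Our main idea is to restore the precision at each step. As long as the flock is ordered, the total size of its fluctuations is bounded. Hence among the many windows below a given scale there is one which carries almost none. Rotated copies of the solution are flat in that window, and we use them to show that a freshly started solution is flat as well. The latter then serves as a reference on a range of scales of the form $[r,r^{1+c}]$. The error is a negative power of $\log r$, which is summable over such ranges.

The article is organised as follows. Section \ref{sec:frame} contains the assumptions and the main results. The three estimates are stated in Section \ref{sec:first}. Theorem \ref{thm1} is proved in Section \ref{sec:proof1} and Theorem \ref{thm2} in Section \ref{sec:proof2}. The averaging lemma is proved in Appendix \ref{app}.

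\subsection{Notations and conventions}

\begin{enumerate}[$\bullet$]
\item $R_a$ is the rotation of angle $a$, and $y_\pm=\max(\pm y,0)$.
\item $S_h=e^{h\Delta}$ is the spatial convolution with the heat kernel $G_h$, and $S_0$ is the identity. It averages over distances of order $\sqrt h$.
\item A random field is \emph{stationary} if its law is invariant under spatial translations. We then write $\|f\|_p=(\E|f(0)|^p)^{1/p}$.
\item For a stationary field $f(t,x)$ and a stationary measure $\mu$ on $\R\times\R^2$,
\[
\|f\|_{p,\tau}=\Big(\frac1\tau\int_\R\|f(t)\|_p^p\,\dd t\Big)^{1/p},\qquad \|\mu\|_{1,\tau}=\frac1\tau\,\E|\mu|\big(\R\times[0,1]^2\big).
\]
When we work on a time interval $[0,\tau]$, fields are extended by zero outside it.
\item For $\bA=(A^0,A')$ with values in $\R\times\R^2$, we set $\Div\bA=\partial_tA^0+\nabla\cdot A'$.
\item The constants $C,c>0$ may change from line to line. They depend on $\lambda,\nu,K$ and on the function $\varphi$ below, but never on $\sigma\le1$. The notation $O(f)$ stands for a term bounded pointwise by $Cf$.
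\end{enumerate}

\section{Framework and main results}\label{sec:frame}

\subsection{Functional set up}

Let $\nu>0$ and $0<\sigma\leq1$. Let $W$ be a space-time white noise on $\R\times\R^2$ and let $\xi=\varphi*W$, where $\varphi\ge0$ is smooth, radial, compactly supported and of integral one.

\begin{assumption}[Finite second moment]\label{ass1}
The kernel $K\ge0$ is radial and $\int(1+|z|^2)K(z)\dd z<\infty$.
\end{assumption}

\begin{assumption}[Tail]\label{ass2}
There is $k_0>0$ such that for all $z\in\R^2$,
\[
K(z)\ge k_0(1+|z|)^{-4}\exp\big(-\sqrt{\log(1+|z|)}\big).
\]
\end{assumption}

Both assumptions hold for any positive multiple of $(1+|z|^2)^{-2}\log^{-2}(2+|z|^2)$. Let $\LL\theta$ denote the sum of the first two terms on the right-hand side of \eqref{model}. By Assumption \ref{ass1} and Taylor's formula, it behaves like a Laplacian at large scales:
\begin{equation}\label{LS}
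\|\LL G_h\|_{L^1(\R^2)}\le C/h.
\end{equation}

When $\lambda>0$, a change of the time unit reduces to $\lambda=1$, which we assume in the proofs. The transport term is then $\nabla\cdot F(\theta)$, where
\[
F(\theta)=(\sin\theta,-\cos\theta),\qquad F(\theta+a)=R_aF(\theta).
\]
We also set $U(\theta)=(\theta,F(\theta))\in\R^3$. This map is $2$-Lipschitz.

\subsection{Well-posedness and symmetries}

The semigroup $e^{t\LL}$ is the convolution with a probability density whose gradient has $L^1$ norm at most $Ct^{-1/2}$. The solution started from $g$ at time $s$ is defined by
\begin{equation}\label{mild}
\theta(t)=e^{(t-s)\LL}g-\int_s^t\nabla e^{(t-r)\LL}\cdot F(\theta(r))\,\dd r+\sigma\int_s^te^{(t-r)\LL}\varphi*W(\dd r).
\end{equation}
Since $F$ is bounded and Lipschitz, the middle term is determined, for each realisation of the noise, by a fixed point argument in $L^\infty$.

The data used in the estimates below are constants, or rotated and shifted values of solutions started from constants. They are always independent of the later noise. For such data the solution is stationary and smooth in $x$. It has finite moments, as do its spatial derivatives, by differentiation of \eqref{mild} and Gronwall's lemma.

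Uniqueness gives three symmetries.
\begin{enumerate}[(S1)]
\item If $\theta$ is a solution, then $a+\theta(t,R_{-a}x)$ is a solution for the rotated noise.
\item If $\theta$ is a solution, then $-\theta(t,x_1,-x_2)$ is a solution for the opposite of the reflected noise.
\item If $\theta$ is a solution, then $\theta+2\pi$ is a solution for the same noise.
\end{enumerate}
The transformed noises have the same law as the original one.

From now on, $\theta$ denotes the solution started from the aligned state $0$ at time $0$. By (S2), the law of $\theta(t,0)$ is symmetric. By It\^o's formula and stationarity,
\begin{equation}\label{ito}
\|\theta(t)\|_2^2\le\sigma^2\|\varphi\|_{L^2}^2\,t.
\end{equation}

\subsection{Main results}

We first recall what happens when the flock does not move.

\begin{proposition}[No order without transport]\label{MWprop}
Let $\lambda=0$ and let Assumption \ref{ass1} hold. For every $\sigma>0$ and $t\ge2$, we have $|\E e(\theta(t,x))|\le t^{-c\sigma^2}$.
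\end{proposition}

\begin{proof}
The Fourier symbol of $-\LL$ is at most $C|k|^2$. Hence $\theta(t,x)$ is a centred Gaussian variable with variance at least
\[
c\sigma^2\int_0^t\!\!\int|\hat\varphi(k)|^2e^{-Cs|k|^2}\dd k\,\dd s\ge c\sigma^2\log t.\qedhere
\]
\end{proof}

\begin{theorem}[Long-range order]\label{thm1}
Let $\lambda>0$ and let Assumptions \ref{ass1} and \ref{ass2} hold. There is $\sigma_0\in(0,1)$ such that for $0<\sigma\le\sigma_0$,
\[
\sup_{t\ge0}\|\theta(t)\|_{3/2}\le C|\log\sigma|^{-c}\le\frac18.
\]
In particular, $\E\cos\theta(t,x)\ge 1-C|\log\sigma|^{-c}\geq 7/8$ for all $t\ge0$ and $x\in\R^2$.
\end{theorem}

\begin{theorem}[Flocking states]\label{thm2}
Under the hypotheses of Theorem \ref{thm1}, let $\sigma\le\sigma_0$ and $a\in\R$. As $s\to+\infty$, the solution started from the constant $a$ at time $-s$ converges to a solution $\theta^a_\infty$ defined for all $t\in\R$. At time $0$ and for $s\ge2$, the error is at most $C(\log s)^{-c}$ in the norm $\|\cdot\|_{3/2}$.

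The field $\Omega^a=e(\theta^a_\infty)$ is invariant in law and mixing under space-time translations. There is $m\ge7/8$, independent of $a$, such that
\[
\E\,\Omega^a(t,x)=m\,e(a)\qquad\text{and}\qquad\lim_{|t|+|x|\to\infty}\E\big[\Omega^a(0,0)\cdot\Omega^a(t,x)\big]=m^2.
\]
The laws of the fields $\Omega^a(0,\cdot)$, $a\in[0,2\pi)$, are mutually singular.
\end{theorem}

\begin{rem}
A condition on $\sigma$ is expected to be necessary. For large noise, a phase with only quasi-long-range order is predicted in \cite{JE,SP}.
\end{rem}

\begin{rem}
Assumption \ref{ass2} is used only in Lemma \ref{order}(ii). It does not produce order by itself, as Proposition \ref{MWprop} shows. We expect the theorems to hold for compactly supported $K$ and for $K=0$, but our proof does not cover these cases.
\end{rem}

\section{First estimates}\label{sec:first}

\subsection{Local ordering of coupled solutions}

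Let $u,v$ be two jointly stationary solutions on $[0,\tau]$, driven by the same noise. Set $w=u-v$, $\iota=\1_{w>0}$ and
\[
\bQ(u,v)=\iota\,\big(U(u)-U(v)\big),\qquad d_h(u,v)=\iota\,S_hw_-+(1-\iota)\,S_hw_+.
\]
The first component of $\bQ$ is $w_+$. The field $d_h$ measures the failure of $w$ to keep its sign on the scale $\sqrt h$. Indeed,
\begin{equation}\label{dh}
d_h(x)=\int G_h(y-x)\,|w(y)|\,|\iota(y)-\iota(x)|\,\dd y.
\end{equation}

\begin{lemma}[Ordering]\label{order}\leavevmode
\begin{enumerate}[(i)]
\item On $(0,\tau)\times\R^2$ we have $\Div\bQ=\LL w_+-\mu$, where $\mu\ge0$ is a stationary measure. The function $t\mapsto\E w_+(t)$ is nonincreasing and $\|\mu\|_{1,\tau}\le\E w_+(0)/\tau$.
\item For $h\ge1$, we have $\|d_h\|_{1,\tau}\le C\,h\,e^{\sqrt{\log h}}\,\E w_+(0)/\tau$.
\item Pointwise, $S_hw_+\le(S_hw)_++d_h$ and
\[
\big|S_h\bQ-\iota\,S_h(U(u)-U(v))\big|\le2d_h,\qquad\big|S_h(U(u)-U(v))\big|\le2|S_hw|+4d_h.
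\]
\end{enumerate}
\end{lemma}

\begin{proof}
The noise cancels in the equation for $w$. Multiply this equation by $j_\epsilon(w)$, where $j_\epsilon$ is smooth and nondecreasing, equals $0$ on $\R_-$ and $1$ on $[\epsilon,\infty)$, and satisfies $j_\epsilon'\le2/\epsilon$. The Laplacian dissipates the nonnegative term $\nu j_\epsilon'(w)|\nabla w|^2$. The flux leaves a remainder bounded by $|w|j'_\epsilon(w)|\nabla w|$, which tends to zero by dominated convergence. For the nonlocal term we use the identity
\[
\iota(x)\big(w(y)-w(x)\big)=w_+(y)-w_+(x)-|w(y)|\,|\iota(y)-\iota(x)|.
\]
Letting $\epsilon\to0$ gives the equation in (i), with
\begin{equation}\label{mu}
\mu\ge\int K(y-x)\,|w(y)|\,|\iota(y)-\iota(x)|\,\dd y.
\end{equation}
Taking expectations and using stationarity gives the rest of (i).

For $h\ge1$ we have $1+|z|\le\sqrt h\,(1+|z|/\sqrt h)$. Assumption \ref{ass2} thus yields
\[
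1/K(z)\le Ch^2e^{\sqrt{\log h}}(1+|z|/\sqrt h)^5,
\]
and so $G_h\le Che^{\sqrt{\log h}}K$. Point (ii) follows from \eqref{dh}, \eqref{mu} and (i).

Point (iii) follows from the definition of $d_h$, from $|U(u)-U(v)|\le2|w|$ and from the identity $S_h|w|=|S_hw|+2\min(S_hw_+,S_hw_-)$.
\end{proof}

Let $u_a$ be the solution started from the constant $a$ at time $0$, so that $u_0=\theta$. By (i) and (S3),
\begin{equation}\label{ladder}
u_a\le u_{a'}\ \text{ for }a\le a',\qquad u_{a+2\pi}=u_a+2\pi.
\end{equation}
By (S3), the lemma also applies to $u$ and $v+2\pi i$ for every integer $i$. We will sum over these translates with the help of
\begin{equation}\label{Lambda}
\Lambda(y)=\sum_{i\ge0}(1+i)^{-1/2}(|y|-2\pi i)_+,\qquad c|y|^{3/2}\le\Lambda(y)\le C\big(|y|+|y|^{3/2}\big).
\end{equation}

\subsection{Concentration of spatial averages}

\begin{lemma}[Concentration]\label{conc}
Let $u^1,\dots,u^m$ be jointly stationary solutions on $[0,t]$, driven by the same noise. Let $h\ge0$ and
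\[
Z=\Gamma\big(S_hU(u^1(t)),\dots,S_hU(u^m(t))\big),\qquad\text{where }|\Gamma(y)-\Gamma(y')|\le\sum_i|y_i-y_i'|.
\]
Then, for all $H>0$,
\[
\big\|S_HZ-\E[S_HZ\mid u^1(0),\dots,u^m(0)]\big\|_2\le Cm\sqrt{t/H}.
\]
\end{lemma}

\begin{proof}
We use the Malliavin derivative $D_{s,z}$ with respect to $W$ (see \cite{nualart}). Since $F$ is smooth with bounded derivatives, $D_{s,z}u^i(t,y)=\sigma p^i_{s,z}(t,y)$, where $p^i_{s,z}$ solves
\[
\partial_tp+\nabla\cdot\big(F'(u^i)p\big)=\LL p,\qquad p(s)=\varphi(\cdot-z).
\]
This equation preserves positivity and mass, so $p^i_{s,z}(t,\cdot)$ is a probability density. Therefore
\[
|D_{s,z}S_HZ(0)|\le2\sigma\sum_i\int G_{H+h}(y)\,p^i_{s,z}(t,y)\,\dd y\le Cm/H.
\]
By stationarity, $\int\E p^i_{s,z}(t,y)\,\dd z=\int\E p^i_{s,0}(t,y-z)\,\dd z=1$. Hence $\E\int|D_{s,z}S_HZ(0)|\,\dd z\le2m$. Combining the two bounds,
\[
\E\int_0^t\!\!\int|D_{s,z}S_HZ(0)|^2\,\dd z\,\dd s\le Cm^2t/H.
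\]
We conclude with the Gaussian Poincar\'e inequality, applied conditionally on the data.
\end{proof}

In particular,
\begin{equation}\label{conc2}
\|S_H\theta(t)\|_2\le C\sqrt{t/H},\qquad\big\|S_H|\theta(t)|\big\|_2\le\|\theta(t)\|_1+C\sqrt{t/H}.
\end{equation}

\subsection{An averaging lemma}

The next lemma is the only place where the self-transport helps. Its proof is given in Appendix \ref{app}.

\begin{lemma}[Averaging]\label{avg}
Let $p\in\{5/4,3/2\}$, $N\ge4$ and $\eta=2\pi/N$. Let $V_j=R_{j\eta}V_0$ with $1/4\le|V_0|\le1$. For $0\le j<N$, let
\[
\bA_j=\eta f_j\,(1,V_j)+\bE_j,
\]
where the fields $f_j,\bE_j$ are jointly stationary and vanish for $t\notin[0,\tau]$. Assume that the $\Div\bA_j$ are measures on $\R\times\R^2$. Then for every $H>0$ one can write $(1-S_H)\sum_jA_j^0=X+Y$, with
\begin{align*}
\|X\|_{p,\tau}&\le C\eta^c\max_j\|f_j\|_{p,\tau}+C\eta^{-1/3}\sum_j\|\bE_j\|_{p,\tau},\\
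\|Y\|_{1,\tau}&\le C\eta^{-1/3}\sqrt H\sum_j\|\Div\bA_j\|_{1,\tau}.
\end{align*}
\end{lemma}

The velocities $V_j$ will arise as follows. Given $\Phi\in\R^2$ with $1/2\le|\Phi|\le1$, set $\bU(\ell)=(\ell,R_\ell\Phi)$. Then
\begin{equation}\label{Vj}
\bU((j+1)\eta)-\bU(j\eta)=\eta\,(1,V_j),
\end{equation}
with vectors $V_j$ as in the lemma.

\section{Long-range order (proof of Theorem \ref{thm1})}\label{sec:proof1}

In this section, $T$ is larger than a constant $T_0$ which does not depend on $\sigma$. We set
\[
n=\log T,\qquad L=e^{2\sqrt n},\qquad\kappa=10^{-3}.
\]
Thus $L$ is larger than any power of $n$ and smaller than any positive power of $T$. For $1\le h\le T$, the factor $e^{\sqrt{\log h}}$ in Lemma \ref{order} is at most $L^{1/2}$. We work under the hypothesis
\begin{equation}\label{HT}\tag{H$_T$}
\|\theta(t)\|_{3/2}\le1/8\quad\text{for all }t\le T,
\end{equation}
which is removed in Subsection \ref{sec:end}.

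\subsection{A flat family of reference solutions}

\begin{proposition}\label{propA}
Assume \eqref{HT}. There are $h$ and $\tau=hL$, both in $[T^{0.8},T^{0.9}]$, and $\Phi\in\R^2$ with $1/2\le|\Phi|\le1$, such that for all $a\in\R$,
\[
\|S_hU(u_a)-\bU(a)\|_{1,\tau}\le Cn^{-c}.
\]
\end{proposition}

\begin{proof}
By (S1), it is enough to treat $u=u_0$.

\medskip\noindent\textbf{Step 1.} \textit{A window of scales with small fluctuations.}

Let $t_0$ be uniform on $[0,T/2]$. Let $g$ be a field with the law of $\theta(t_0)$, independent of $W$. Let $\tilde g$ be $g$ truncated at $\pm n^{1/4}$. By \eqref{HT},
\[
\|g-\tilde g\|_1\le n^{-1/8},\qquad\|\tilde g\|_2^2\le n^{1/8}.
\]
Put $h_i=T^{0.8}L^{4i}$. At least $c\sqrt n$ of the intervals $[h_i,h_{i+1}]$ lie in $[T^{0.8},T^{0.9}]$. For a stationary field $X$, the spectral representation gives
\[
\sum_i\|(S_{h_i}-S_{h_{i+1}})X\|_2^2\le\|X\|_2^2.
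\]
Apply this to $X=(\tilde g,F(g))$. One of the intervals, say $[h,h']$ with $h'=hL^4$, satisfies
\begin{equation}\label{gap}
\|(S_h-S_{h'})U(g)\|_1\le C\epsilon,\qquad\epsilon:=n^{-1/8}.
\end{equation}
We set $\tau=hL$, $N=\lceil\epsilon^{-1/10}\rceil$ and $\eta=2\pi/N$.

Fix a smooth function $\zeta$ with $\1_{[-1,1]}\le\zeta\le\1_{[-2,2]}$, and define
\[
z_0=\E\zeta(S_hg),\qquad\Phi=z_0^{-1}\,\E\big[\zeta(S_hg)\,R_{-S_hg}\,S_hF(g)\big].
\]
By \eqref{HT}, $z_0\ge7/8$ and $|\Phi-F(0)|\le2\|g\|_1/z_0\le2/7$. Hence $1/2\le|\Phi|\le1$.

\medskip\noindent\textbf{Step 2.} \textit{Rotated copies.}

Let $v^a$ be the solution on $[0,\tau]$ started from $a+g\circ R_{-a}$ and driven by the same noise as $u$. Define
\[
\bar V^a=(\rho^a,\psi^a)=\E\big[S_{h'}U(v^a)\mid g\big].
\]
This field depends only on $g$. By (S1),
\begin{equation}\label{cov}
\rho^a(t,x)=a+\rho^0(t,R_{-a}x),\qquad\psi^a(t,x)=R_a\psi^0(t,R_{-a}x).
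\end{equation}

The field $v^0(t)$ has the law of $\theta(t_0+t)$. The laws of $t_0+t$ and $t_0$ differ by at most $C\tau/T$ in total variation. Using \eqref{HT}, we see that \eqref{gap} also holds with $v^0(t)$ in place of $g$. Since $\tau/h'=L^{-3}$, Lemma \ref{conc} and (S1) then give
\begin{equation}\label{pred}
\|S_hU(v^a(t))-\bar V^a(t)\|_1\le C\epsilon,\qquad0\le t\le\tau.
\end{equation}
The maps $(\rho,\psi)\mapsto\zeta(\rho)$ and $(\rho,\psi)\mapsto\zeta(\rho)R_{-\rho}\psi$ are bounded and Lipschitz for $|\psi|\le1$. Consequently, for all $t\leq\tau$,
\begin{equation}\label{means}
\E\zeta(\rho^0)=z_0+O(\epsilon),\qquad\E\big[\zeta(\rho^0)R_{-\rho^0}\psi^0\big]=z_0\Phi+O(\epsilon).
\end{equation}

Only $a\in[-3,10]$ will matter. For such $a$, let
\[
r^a=d_h(u,v^a)+|S_hU(v^a)-\bar V^a|.
\]
Lemma \ref{order}(ii) gives $\|d_h\|_{1,\tau}\le CL^{-1/2}$, so that $\|r^a\|_{1,\tau}\le C\epsilon$. Also $\|r^a\|_{3/2,\tau}\le C$ by \eqref{HT}. By interpolation,
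\begin{equation}\label{ra}
\|r^a\|_{5/4,\tau}\le C\epsilon^{2/5}\le C\eta^4.
\end{equation}

Write $\bar u=S_hu$ and $\bar U=S_hU(u)$. We claim that wherever $|\rho^a-\ell|\le\eta^2$,
\begin{align}
|\bar U-\bar V^a|&\le C\big(|\bar u-\ell|+\eta^2+r^a\big),\label{c1}\\
S_h\bQ(u,v^a)&=\1_{\bar u>\ell}\,(\bar U-\bar V^a)+O(\eta^2+r^a).\label{c2}
\end{align}
Lemma \ref{order}(iii) gives \eqref{c1}. It also gives \eqref{c2} with $\iota=\1_{u>v^a}$ in place of $\1_{\bar u>\ell}$. Suppose that these two indicators differ, say $\iota=1$ and $\bar u\le\ell$. Then $-d_h\le S_h(u-v^a)\le\eta^2+r^a$, so that $\bar U-\bar V^a=O(\eta^2+r^a)$ by Lemma \ref{order}(iii) again. The other case is symmetric. This proves \eqref{c2}.

\medskip\noindent\textbf{Step 3.} \textit{Averaging over the copies.}

Let $\beta\ge0$ be a smooth function of integral one, supported in $[-\eta^2,\eta^2]$, with $\beta\le C\eta^{-2}$ and $|\beta'|\le C\eta^{-4}$. Let $\E'$ denote the expectation over $g$, the noise $W$ being fixed. For $\ell\in[0,2\pi]$, define the stationary field
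\[
\bC_\ell=z_0^{-1}\int\E'\big[\omega^a_\ell\,S_h\bQ(u,v^a)\big]\dd a,\qquad\omega^a_\ell=\beta(\rho^a-\ell)\,\zeta(\rho^a-a).
\]
The weight $\omega^a_\ell$ vanishes unless $a\in[-3,10]$. It selects the copies whose local value is close to $\ell$.

At a given point, \eqref{cov} shows that $(\rho^a,\psi^a)$ has the law of $(a+\rho^0,R_a\psi^0)$. We integrate first in $a$ and then use \eqref{means}. This gives
\[
z_0^{-1}\!\int\E'\omega^a_\ell\,\dd a=1+O(\epsilon),\qquad z_0^{-1}\!\int\E'[\omega^a_\ell\bar V^a]\,\dd a=\bU(\ell)+O(\eta^2).
\]
The field $\bar U$ does not depend on $g$. Averaging \eqref{c1} and \eqref{c2} therefore yields
\begin{equation}\label{Cl}
|\bar U-\bU(\ell)|\le C(|\bar u-\ell|+r),\qquad\bC_\ell=\1_{\bar u>\ell}\,(\bar U-\bU(\ell))+O(r),
\end{equation}
where
\[
r=\eta^2+\epsilon|\bar u|+\eta^{-2}\int_{-3}^{10}\E'r^a\,\dd a.
\]
By \eqref{ra}, $\|r\|_{5/4,\tau}\le C\eta^2$.

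\medskip\noindent\textbf{Step 4.} \textit{The currents $\bC_\ell$ are almost conserved.}

We show that
\begin{equation}\label{divC}
\|\Div\bC_\ell\|_{1,\tau}\le C\eta^{-4}(h')^{-1/2}.
\end{equation}
First let the derivatives fall on $S_h\bQ$. By Lemma \ref{order}(i) and \eqref{LS}, the contribution is at most $C\eta^{-2}(h^{-1}+\tau^{-1})$, including the jumps at $t=0$ and $t=\tau$. This is acceptable because $h\ge T^{0.8}$ and $h'\le T^{0.9}$.

Next let the derivatives fall on the weight. The spatial part of $\bQ$ is bounded, so the contribution is at most $C\eta^{-4}$ times
\[
\sup_{a,t}\ \E\Big[|\nabla\rho^a|+|\partial_t\rho^a|\,S_h(u-v^a)_+\Big].
\]
We have $\|\nabla\rho^a\|_1\le C(h')^{-1/2}$. The equation for $v^a$ and the boundedness of $F$ give
\[
\partial_t\rho^a=\E[\LL S_{h'}v^a\mid g]+O\big((h')^{-1/2}\big).
\]
By \eqref{LS}, \eqref{conc2} and (S1),
\[
\|\LL S_{h'}v^a\|_2\le C(h')^{-1}\sqrt{T/h},\qquad\|S_h(u-v^a)_+\|_2\le C\sqrt{T/h}.
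\]
The product of these two bounds is at most $C(h')^{-1/2}$, since $T/h\le T^{0.2}\le\sqrt{h'}$. Together with $\|S_h(u-v^a)_+\|_1\le C$, this proves \eqref{divC}.

\medskip\noindent\textbf{Step 5.} \textit{Conclusion.}

For $0\le j<N$, let $\bA_j=\bC_{j\eta}-\bC_{(j+1)\eta}$. By \eqref{Cl} and \eqref{Vj},
\[
\bA_j=\eta\,\1_{\bar u>(j+1)\eta}\,(1,V_j)+\bE_j,\qquad\bE_j=O\big(\eta\,\1_{j\eta<\bar u\le(j+1)\eta}+r\big).
\]
The $N$ events in the last term are disjoint. H\"older's inequality in $j$ gives $\sum_j\|\bE_j\|_{5/4,\tau}\le C\eta^{4/5}$. Moreover,
\[
\sum_jA_j^0=\chi(\bar u)+O(r),\qquad\chi(y):=\min(y_+,2\pi).
\]
Apply Lemma \ref{avg} with $p=5/4$ and $H=\tau L=h'/L^2$. Using \eqref{divC}, we obtain
\[
\|(1-S_H)\chi(\bar u)\|_{1,\tau}\le C\eta^c+C\eta^{-6}L^{-1}\le C\eta^c.
\]
By Lemma \ref{conc}, $S_H\chi(\bar u)$ is within $CL^{-1/2}$ of its expectation. Hence
\[
\|\chi(\bar u)-\E\chi(\bar u)\|_{1,\tau}\le C\eta^c.
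\]
By (S2), $\chi(\bar u)$ vanishes with probability at least $1/2$. Thus $\E\chi(\bar u)\le2\E|\chi(\bar u)-\E\chi(\bar u)|$ at each time, and $\|\chi(\bar u)\|_{1,\tau}\le C\eta^c$.

Now $\bar u_+\le\chi(\bar u)+|\bar u|\1_{\bar u>2\pi}$. H\"older's inequality, \eqref{HT} and (S2) give $\|\bar u\|_{1,\tau}\le C\eta^c$. The first bound in \eqref{Cl}, with $\ell=0$, ends the proof.
\end{proof}

\subsection{Fluctuations below the diffusive scale}

By \eqref{conc2}, $S_H\theta(t)$ is small when $H\gg t$. We now show that it stays small for values of $H$ which are smaller than $T$ by a power. The estimate must hold in the norm used in \eqref{HT}, so we have to control large values of $\theta$ as well.

\begin{proposition}\label{propB}
Assume \eqref{HT} and let $H=T^{1-\kappa}$. For every interval $I\subset[0,T]$ of length at least $T^{0.9}$,
\[
\frac1{|I|}\int_I\|S_H\theta(t)\|_{3/2}^{3/2}\,\dd t\le Cn^{-c}.
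\]
\end{proposition}

\begin{proof}
Let $h,\tau,\Phi$ be given by Proposition \ref{propA}, and let $\epsilon$ now denote the bound $Cn^{-c}$ obtained there. Set
\[
N=\lceil\epsilon^{-1/10}\rceil,\qquad\eta=2\pi/N,\qquad M=\lceil T^{10\kappa}\rceil.
\]
The interval $I$ is covered by at most $2|I|/\tau$ subintervals of length $\tau$, so it suffices to treat one of them. After a shift in time, we consider on $[0,\tau]$ the solution $v$ started from $0$ at some time in $[\tau-T,0]$. We compare it with the family $(u_a)$, driven by the same noise. Let
\[
w=v-u_0,\qquad w^*=1+|w|,\qquad\iota_a=\1_{v>u_a}.
\]
By \eqref{HT}, $\|w^*(t)\|_{3/2}\le2$ on $[0,\tau]$.

\medskip\noindent\textbf{Step 1.} \textit{Currents attached to each direction.}

For $0\le j<N$, define
\[
\mathbf{B}_j=\sum_{i=0}^{M-1}\Big(\bQ(v,u_{j\eta+2\pi i})-\bQ(v,u_{(j+1)\eta+2\pi i})\Big),\qquad\bA_j=S_H\mathbf{B}_j.
\]
The sum over $j$ telescopes:
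\begin{equation}\label{tele}
\sum_jB_j^0=w_+-(w-2\pi M)_+.
\end{equation}
By Lemma \ref{order}(i) and \eqref{LS}, and including the jumps at $t=0$ and $t=\tau$,
\begin{equation}\label{divA}
\|\Div\bA_j\|_{1,\tau}\le CM/\tau.
\end{equation}

Let $a'=a+\eta$. By \eqref{ladder}, $0\le u_{a'}-u_a\le2\pi$. We also have
\[
\mathbf q:=\bQ(v,u_a)-\bQ(v,u_{a'})=U(\hat v)-U(u_a),\qquad\hat v=\min(\max(v,u_a),u_{a'}).
\]
For two points $x,y$ at the same time, we distinguish three cases.
\begin{enumerate}[$\bullet$]
\item If $\iota_{a'}(x)=1$, then $|\mathbf q-U(u_{a'})+U(u_a)|(y)\le2\min\big(2\pi,(u_{a'}-v)_+(y)\big)$.
\item If $\iota_a(x)=0$, then $|\mathbf q(y)|\le2\min\big(2\pi,(v-u_a)_+(y)\big)$.
\item In the remaining case, $|\mathbf q(y)|\le2(u_{a'}-u_a)(y)$.
\end{enumerate}
We sum over $a=j\eta+2\pi i$ and integrate against $G_h(y-x)\,\dd y$. The difference $U(u_{a'})-U(u_a)$ does not depend on $i$, by \eqref{ladder}. We get
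\begin{equation}\label{SB}
S_h\mathbf B_j=f_j\,S_h\big(U(u_{(j+1)\eta})-U(u_{j\eta})\big)+O\Big(b_j\,S_h(u_{(j+1)\eta}-u_{j\eta})+\bar D_j+\bar D_{j+1}\Big).
\end{equation}
Here, with all sums taken over $0\le i<M$,
\[
f_j=\sum_i\iota_{(j+1)\eta+2\pi i},\qquad b_j=\sum_i\big(\iota_{j\eta+2\pi i}-\iota_{(j+1)\eta+2\pi i}\big),
\]
and $\bar D_j(x)=\int G_h(y-x)D_j(x,y)\,\dd y$, where
\[
D_j(x,y)=\sum_i\min\big(2\pi,|v-u_{j\eta+2\pi i}|(y)\big)\,\big|\iota_{j\eta+2\pi i}(x)-\iota_{j\eta+2\pi i}(y)\big|.
\]
Note that $0\le f_j\le\min(M,w^*)$, $b_j\in\{0,1\}$ and $\sum_jb_j\le1$.

Finally, let
\[
Z=\sum_{j=0}^{N-1}\Big|S_h\big(U(u_{(j+1)\eta})-U(u_{j\eta})\big)-\eta(1,V_j)\Big|.
\]
We have $Z\le C$, because the nonnegative gaps $u_{(j+1)\eta}-u_{j\eta}$ add up to $2\pi$. Proposition \ref{propA} and \eqref{Vj} give $\|Z\|_{1,\tau}\le2N\epsilon$. Applying $S:=S_{H-h}$ to \eqref{SB}, we obtain
\begin{equation}\label{AE}
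\bA_j=\eta\,(Sf_j)(1,V_j)+\bE_j,\qquad\bE_j=O\Big(S\big[\min(M,w^*)Z+\eta b_j+\bar D_j+\bar D_{j+1}\big]\Big).
\end{equation}

\medskip\noindent\textbf{Step 2.} \textit{The ordering errors.}

We claim that
\begin{equation}\label{Dbound}
\|\bar D_j\|_{3/2,\tau}\le CL^{-1/4},\qquad0\le j\le N.
\end{equation}
Fix $j,x,y$ and write $a_i=j\eta+2\pi i$. Call $i$ crossed if $\iota_{a_i}(x)\ne\iota_{a_i}(y)$. If there are $k\ge1$ crossed indices, they are consecutive. The corresponding values of $|v-u_{a_i}|(y)$ are $d,\ d+2\pi,\ \dots,\ d+2\pi(k-1)$ for some $d\ge0$. Thus $D_j\le\min(2\pi,d)+2\pi(k-1)$, and
\[
D_j^2\le C\sum_{i\text{ crossed}}|v-u_{a_i}|(y).
\]
Every crossed index satisfies $1+i\le w^{**}:=w^*(x)+w^*(y)$. By \eqref{dh},
\[
\int G_h(y-x)\,D_j^2\,(w^{**})^{-1/2}\,\dd y\le C\sum_i(1+i)^{-1/2}\,d_h(v,u_{a_i})(x).
\]
By Lemma \ref{order}(ii), the $\|\cdot\|_{1,\tau}$ norm of the right-hand side is at most
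\[
CL^{-1/2}\,\E\Lambda(v(0))\le CL^{-1/2}.
\]
Now write
\[
D_j^{3/2}=\big(D_j^2(w^{**})^{-1/2}\big)^{3/4}\big((w^{**})^{3/2}\big)^{1/4}.
\]
The inequalities of Jensen and H\"older give $\|\bar D_j\|_{3/2,\tau}^{3/2}\le CL^{-3/8}$, which is \eqref{Dbound}.

\medskip\noindent\textbf{Step 3.} \textit{The errors of the reference solutions.}

Large values of $w$ could be located where $Z$ is not small. The averaging $S$ removes this difficulty. Indeed, set $Z'=|SZ-\E Z|$. By Lemma \ref{conc}, at each time,
\[
\|Z'\|_2\le CN\sqrt{\tau/H}\le CNT^{-49\kappa}.
\]
H\"older's inequality and the bound $Z\le C$ give, pointwise,
\[
S\big[\min(M,w^*)Z\big]\le C\big(S[\min(M,w^*)^{3/2}]\big)^{2/3}(SZ)^{1/3}\le C\big(S[(w^*)^{3/2}]\big)^{2/3}(\E Z)^{1/3}+CM(Z')^{1/3}.
\]
Since $\E Z$ depends only on time and $\|w^*(t)\|_{3/2}\le2$, it follows that
\[
\big\|S[\min(M,w^*)Z]\big\|_{3/2,\tau}\le C(N\epsilon)^{1/3}+CNT^{-6\kappa}\le C\eta^3.
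\]
Moreover $\sum_j\|\eta b_j\|_{3/2,\tau}\le\eta N^{1/3}$. Together with \eqref{AE} and \eqref{Dbound}, this gives
\begin{equation}\label{Ebound}
\sum_j\|\bE_j\|_{3/2,\tau}\le C\eta^{2/3},\qquad\max_j\|Sf_j\|_{3/2,\tau}\le2.
\end{equation}

\medskip\noindent\textbf{Step 4.} \textit{Conclusion.}

Apply Lemma \ref{avg} with $p=3/2$ at the scale $H'=T^{1.1}$. By \eqref{Ebound}, the first term of the decomposition has norm at most $C\eta^c$. By \eqref{divA}, the second has norm at most $CN^2T^{0.55}M/\tau\le CT^{-0.2}$. In \eqref{tele} we have
\[
\|(w-2\pi M)_+\|_{1,\tau}\le CM^{-1/2}\le CT^{-5\kappa}.
\]
Therefore $(1-S_{H'})S_Hw_+=X+Y$, with
\begin{equation}\label{XY}
\|X\|_{3/2,\tau}\le C\eta^c,\qquad\|Y\|_{1,\tau}\le CT^{-5\kappa}.
\end{equation}
By (S2), the same holds for $w_-$, hence for $w$. By \eqref{conc2},
\[
\|S_{H'}S_Hw\|_{2,\tau}\le CT^{-0.05},\qquad\|S_Hu_0\|_{2,\tau}\le CT^{-49\kappa}.
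\]
These two terms can be absorbed in $X$. Hence $S_Hv=X+Y$ on $[0,\tau]$, with bounds of the form \eqref{XY}.

Finally, $|S_Hv|\le2|X|+Y'$, where $Y'=|S_Hv|\,\1_{|S_Hv|\le2|Y|}$. We have $\|Y'\|_{1,\tau}\le CT^{-5\kappa}$, and $\|Y'\|_{2,\tau}\le CT^{\kappa/2}$ by \eqref{conc2}. By interpolation,
\[
\|Y'\|_{3/2,\tau}\le\|Y'\|_{1,\tau}^{1/3}\,\|Y'\|_{2,\tau}^{2/3}\le CT^{-4\kappa/3}.
\]
Thus $\|S_Hv\|_{3/2,\tau}\le C\eta^c\le Cn^{-c}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}\label{sec:end}

Let $\theta^{(s)}$ be the value at time $0$ of the solution started from $0$ at time $-s$. It has the law of $\theta(s)$. All these fields are built from the same noise $W$.

\begin{proposition}\label{propC}
Assume \eqref{HT}. For all $s\in[T^{1-\kappa/2},T]$,
\[
\|\theta^{(T)}-\theta^{(s)}\|_{3/2}\le Cn^{-c}.
\]
\end{proposition}

\begin{proof}
Let $w$ be the difference of the two solutions on $[-s,0]$, and let $H=T^{1-\kappa}$. By \eqref{HT}, $\E\Lambda(w(-s))\le C$. Apply Lemma \ref{order} to each of the differences $\pm w-2\pi i$, and sum with the weights of \eqref{Lambda}. By point (i), $\E\Lambda(w(t))$ is nonincreasing. By points (ii) and (iii),
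\[
\E\Lambda(w(0))\le\frac1s\int_{-s}^0\E\Lambda(w(t))\,\dd t\le\frac1s\int_{-s}^0\E\Lambda(S_Hw(t))\,\dd t+C\,\frac{HL^{1/2}}s.
\]
The last term is at most $CT^{-\kappa/2}L^{1/2}$. The last time average is at most $Cn^{-c}$, by \eqref{Lambda} and by Proposition \ref{propB} applied on $[T-s,T]$ and on $[0,s]$. The lower bound in \eqref{Lambda} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\sigma\le1/T_0$, and let $T$ be such that \eqref{HT} holds. Set $q=1-\kappa/2$ and $t_k=T^{q^k}$. Let $k^*$ be the first index $k\geq0$ for which $t_k\le1/\sigma$.

For $k<k^*$, we have $T_0\le t_k\le T$, so Proposition \ref{propC} applies with $t_k$ in place of $T$. The numbers $\log t_k$, $k<k^*$, form a geometric sequence and they all exceed $|\log\sigma|$. With \eqref{ito}, we get
\[
\|\theta(T)\|_{3/2}\le\|\theta(t_{k^*})\|_2+C\sum_{k<k^*}(\log t_k)^{-c}\le C\sqrt\sigma+C|\log\sigma|^{-c}.
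\]
Choose $\sigma_0$ so that the right-hand side is at most $1/16$ for $\sigma\le\sigma_0$. The function $t\mapsto\|\theta(t)\|_{3/2}$ is continuous and vanishes at $t=0$. By the bound above, there is no first time at which it reaches $1/8$. Hence \eqref{HT} holds for every $T$, and so does the bound. The last assertion follows from $\cos\theta\ge1-|\theta|$.
\end{proof}

\section{Flocking states (proof of Theorem \ref{thm2})}\label{sec:proof2}

By (S1), it is enough to construct $\theta^0_\infty$. Hypothesis \eqref{HT} now holds for all $T$. Let $T_0\le s\le s'$ and $q=1-\kappa/2$. Apply Proposition \ref{propC} along the sequence $s,s^{1/q},s^{1/q^2},\dots$, stopped at $s'$. This gives
\[
\|\theta^{(s')}-\theta^{(s)}\|_{3/2}\le C\sum_{k\ge0}(q^{-k}\log s)^{-c}\le C(\log s)^{-c}.
\]
For $2\le s<T_0$, the same bound holds with a larger constant. The solutions started at time $-s$ therefore converge at time $0$, and by time translation at every time, to a field $\theta_\infty^0$. Since $F$ is Lipschitz, we can pass to the limit in \eqref{mild} between any two times. Hence $\theta^0_\infty$ is a solution.

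This field is a measurable function of $W$ which commutes with space-time translations. White noise is mixing under these translations, so $\theta^0_\infty$ is invariant in law and mixing.

By (S2) and Theorem \ref{thm1}, $\E e(\theta^0_\infty)=m\,e(0)$ with $m\ge7/8$. By (S1), $\E\Omega^a=m\,e(a)$. Mixing gives the limit of the correlations. Finally, by the ergodic theorem, the average of $\Omega^a(0,\cdot)$ over large discs converges almost surely to $m\,e(a)$. These limits are distinct for $a\in[0,2\pi)$, so the laws are mutually singular.\qed

\section{Conclusion}

For the rotation-invariant equation \eqref{model}, self-transport creates long-range order in dimension two, with interactions which cannot do so at equilibrium. This confirms the mechanism proposed by Toner and Tu in a constant-density model without defects.

Several questions remain open. To treat compactly supported kernels, one needs another proof that coupled solutions become ordered near the diffusive scale. Our rate of convergence is logarithmic, whereas an algebraic one is predicted \cite{CS,JE}. Vortices are excluded by the model, and simulations suggest that they can make constant-density flocks metastable \cite{BCS}. Lastly, the comparison principle is lost when the density is a conserved unknown, so that the same question for the particle systems of \cite{vicsek,diez} requires further ideas.

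\appendix

\section{Proof of Lemma \ref{avg}}\label{app}

The argument is the classical resolvent decomposition for velocity averages \cite{GLPS,DLM}, adapted to stationary fields. Let $\alpha=\eta^{1/3}$, let $|\nabla|=(-\Delta)^{1/2}$ act in space, and let $P_s=e^{-s|\nabla|}$ be the Poisson semigroup. Define
\[
\mathcal R_jf(t,x)=\int_0^\infty P_{\alpha s}f(t-s,x-sV_j)\,\dd s,\qquad\mathcal M_j=\alpha|\nabla|\mathcal R_j.
\]
Thus $\mathcal R_j$ is the inverse of $\partial_t+V_j\cdot\nabla+\alpha|\nabla|$, and $\mathcal M_j$ has the symbol
\[
m_j(\omega,k)=\frac{\alpha|k|}{i(\omega+V_j\cdot k)+\alpha|k|}.
\]

\medskip\noindent\textbf{Step 1.} \textit{Bounds on $L^q(\R^3)$.}

A linear change of variables turns $m_j$ into $|k|/(i\omega+|k|)$ and preserves multiplier norms. By the Marcinkiewicz multiplier theorem \cite[Chapter IV]{stein}, $\mathcal M_j$ is bounded on $L^q(\R^3)$ for $1<q<\infty$, uniformly in $j$ and $\alpha$. The same holds for $\alpha\nabla\mathcal R_j$, which is the composition of $\mathcal M_j$ with the Riesz transforms.

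Fix $(\omega,k)$ with $k\ne0$. The $V_j$ are equally spaced on a circle of radius at least $1/4$. Hence at most $C(\alpha^{1/4}/\eta+1)$ indices satisfy $|\omega+V_j\cdot k|\le\alpha^{1/2}|k|$. The other indices satisfy $|m_j|^2\le\alpha$. Consequently $\eta\sum_j|m_j|^2\le C\eta^{1/12}$.

Consider the map $(f_j)\mapsto\eta\sum_j\mathcal M_jf_j$, with the norm $(\eta\sum_j\|f_j\|_{L^q}^q)^{1/q}$ on its domain. For $q=2$ its norm is at most $C\eta^{1/24}$, by the Cauchy--Schwarz inequality and Plancherel's theorem. For $q=6/5$ its norm is at most $C$. By the Riesz--Thorin theorem, for $p\in\{5/4,3/2\}$,
\begin{equation}\label{reso}
\Big\|\eta\sum_j\mathcal M_jf_j\Big\|_{L^p}\le C\eta^c\Big(\eta\sum_j\|f_j\|_{L^p}^p\Big)^{1/p}.
\end{equation}

\medskip\noindent\textbf{Step 2.} \textit{Passage to stationary fields.}

The kernel of $(1-S_H)P_s$ has $L^1$ norm at most $\min(2,CH/s^2)$. Integrating in time, the kernel of $(1-S_H)\mathcal R_j$ has $L^1(\R^3)$ norm at most $C\sqrt H/\alpha$.

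For $\delta>0$, let $B=S_\delta(1-S_H)$. In the same way, $B\mathcal M_j$ and $B\nabla\mathcal R_j$ are convolutions with integrable kernels. Their norms on $L^p(\R^3)$ are bounded as in Step 1, uniformly in $\delta$.

For convolutions with integrable kernels, a bound on $L^p(\R^3)$ implies the same bound for stationary fields in the norm $\|\cdot\|_{p,\tau}$. To see this, apply the bound to the fields restricted to $\{|x|\le\varrho\}$, take the expectation of the $p$-th power, divide by the area and let $\varrho\to\infty$.

\medskip\noindent\textbf{Step 3.} \textit{Decomposition.}

Since $A_j'-V_jA_j^0=E_j'-V_jE_j^0$, we have
\[
(\partial_t+V_j\cdot\nabla)A_j^0=\Div\bA_j-\nabla\cdot(E_j'-V_jE_j^0).
\]
Applying $B\mathcal R_j$ gives
\[
BA_j^0=B\mathcal M_j(\eta f_j+E_j^0)-B\nabla\mathcal R_j\cdot(E_j'-V_jE_j^0)+B\mathcal R_j\Div\bA_j.
\]
Define
\[
Y=\sum_j(1-S_H)\mathcal R_j\Div\bA_j,\qquad X=(1-S_H)\sum_jA_j^0-Y.
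\]
The bound on $Y$ follows from the first estimate of Step 2. The field $S_\delta X$ is the sum over $j$ of the first two terms in the expression of $BA^0_j$. By \eqref{reso} and Step 2,
\[
\|S_\delta X\|_{p,\tau}\le C\eta^c\max_j\|f_j\|_{p,\tau}+\frac C\alpha\sum_j\|\bE_j\|_{p,\tau}.
\]
Letting $\delta\to0$ and using Fatou's lemma ends the proof.\qed

\begin{thebibliography}{99}\small

\bibitem{ACIT} K.~Adachi, N.~Chikami, M.~Ikeda and K.~Taniguchi. Global existence and asymptotic stability of the ordered state for the Malthusian Toner--Tu model. arXiv:2612.09482, 2026.

\bibitem{alibaud} N.~Alibaud. Entropy formulation for fractal conservation laws. \emph{J. Evol. Equ.} 7:145--175, 2007.

\bibitem{BCS} M.~Besse, H.~Chat\'e and A.~Solon. Metastability of constant-density flocks. \emph{Phys. Rev. Lett.} 129:268003, 2022.

\bibitem{BF} \'E.~Bouin and A.~Frouvelle. Quantitative stability of constant equilibria in a non-linear alignment model of self-propelled particles. arXiv:2604.05927, 2026.

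\bibitem{CKM} G.~Cannizzaro, T.~Klose and Q.~Moulard. Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. arXiv:2601.05945, 2026.

\bibitem{CS} H.~Chat\'e and A.~Solon. Dynamic scaling of two-dimensional polar flocks. \emph{Phys. Rev. Lett.} 132:268302, 2024.

\bibitem{chen} L.~Chen, P.~Jentsch, C.~F.~Lee, A.~Maitra, S.~Ramaswamy and J.~Toner. The inconvenient truth about flocks. arXiv:2503.17064, 2025.

\bibitem{DM} P.~Degond and S.~Motsch. Continuum limit of self-driven particles with orientation interaction. \emph{Math. Models Methods Appl. Sci.} 18:1193--1215, 2008.

\bibitem{diez} A.~Diez. Propagation of chaos and moderate interaction for a piecewise deterministic system of geometrically enriched particles. \emph{Electron. J. Probab.} 25, 2020.

\bibitem{DiM} G.~Dimarco and S.~Motsch. Self-alignment driven by jump processes: macroscopic limit and numerical investigation. \emph{Math. Models Methods Appl. Sci.} 26:1385--1410, 2016.

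\bibitem{DLM} R.~J.~DiPerna, P.-L.~Lions and Y.~Meyer. $L^p$ regularity of velocity averages. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 8:271--287, 1991.

\bibitem{DGR} A.~Dunlap, C.~Graham and L.~Ryzhik. Stationary solutions to the stochastic Burgers equation on the line. \emph{Comm. Math. Phys.} 382:875--949, 2021.

\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76:110--125, 1988.

\bibitem{JE} P.~Jentsch and A.~Erzberger. True and quasi long-range order in Malthusian flocks. arXiv:2608.05851, 2026.

\bibitem{kesten} H.~Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3:296--338, 1993.

\bibitem{kruzhkov} S.~N.~Kruzhkov. First order quasilinear equations in several independent variables. \emph{Math. USSR-Sb.} 10:217--243, 1970.

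\bibitem{LPT} P.-L.~Lions, B.~Perthame and E.~Tadmor. A kinetic formulation of multidimensional scalar conservation laws and related equations. \emph{J. Amer. Math. Soc.} 7:169--191, 1994.

\bibitem{MSW} S.~Merino-Aceituno, C.~Schmeiser and R.~Winter. Stability of equilibria of the spatially inhomogeneous Vicsek-BGK equation across a bifurcation. arXiv:2404.00347, 2024.

\bibitem{MW} N.~D.~Mermin and H.~Wagner. Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models. \emph{Phys. Rev. Lett.} 17:1133--1136, 1966.

\bibitem{nualart} D.~Nualart. \emph{The Malliavin Calculus and Related Topics}. Second edition, Springer, 2006.

\bibitem{pfister} C.-E.~Pfister. On the symmetry of the Gibbs states in two dimensional lattice systems. \emph{Comm. Math. Phys.} 79:181--188, 1981.

\bibitem{rez} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$. \emph{Comm. Math. Phys.} 140:417--448, 1991.

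\bibitem{SP} E.~Sezik and G.~Pruessner. Large spin-wave fluctuations suppress activity in Malthusian flocks. arXiv:2608.05805, 2026.

\bibitem{stein} E.~M.~Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\bibitem{tasaki} H.~Tasaki. Hohenberg--Mermin--Wagner-type theorems for equilibrium models of flocking. \emph{Phys. Rev. Lett.} 125:220601, 2020.

\bibitem{toner} J.~Toner. Birth, death, and flight: a theory of Malthusian flocks. \emph{Phys. Rev. Lett.} 108:088102, 2012.

\bibitem{TT} J.~Toner and Y.~Tu. Long-range order in a two-dimensional dynamical XY model: how birds fly together. \emph{Phys. Rev. Lett.} 75:4326--4329, 1995.

\bibitem{vicsek} T.~Vicsek, A.~Czir\'ok, E.~Ben-Jacob, I.~Cohen and O.~Shochet. Novel type of phase transition in a system of self-driven particles. \emph{Phys. Rev. Lett.} 75:1226--1229, 1995.

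\end{thebibliography}

\end{document}
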